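\documentclass[a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{exs}{Examples}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\T}{\mathbb T}
\newcommand{\bk}{\mathbf k}\newcommand{\bp}{\mathbf p}\newcommand{\bq}{\mathbf q}\newcommand{\bx}{\mathbf x}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\ren}{\mathsf{ren}}\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\newcommand{\dett}{\det\nolimits_2}

\title[Renormalization of a Yukawa Model in $3+1$ Dimensions]{Wave Function Renormalization of a Yukawa Model with Pair Creation in $3+1$ Dimensions}
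\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the ultraviolet cutoff, at every coupling, from the Hamiltonian of a relativistic scalar field on the three-dimensional torus that interacts locally with a Fermi field whose kinetic operator has order two. Examples are the pseudoscalar $\mathsf{Yukawa}_4$ model with an arbitrarily small Wilson term, and the creation of pairs of Schr\"odinger particles. The construction involves two infinite mass renormalizations and an infinite wave function renormalization. The semigroups converge in trace norm on a renormalized Hilbert space, and the fields converge to a non-Fock representation of the canonical relations. The limit is not Gaussian and does not depend on the cutoff function.
\end{abstract}

\maketitle

\section{Introduction}

A local coupling of particles to a quantized field has two effects. The particles emit and absorb field quanta, and the field creates particle-antiparticle pairs out of the vacuum. In three space dimensions, the particle-field Hamiltonians that have been freed from their ultraviolet cutoff retain, to our knowledge, only the first effect. The second one polarizes the vacuum at every point and on every length scale, and it can drive the physical states out of Fock space even in finite volume.

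This paper constructs a Hamiltonian with pair creation in $3+1$ dimensions. Formally, it is
\begin{equation}\label{eq:formal}
H=\int_{\T^3}\Bigl(\psi^*\bigl(\boldsymbol\alpha\cdot\bp+\alpha_4(m+\kappa\bp^2)\bigr)\psi+\tfrac12\bigl(\pi^2+|\nabla\phi|^2+\mu^2\phi^2\bigr)+g\,\phi\,\psi^*\alpha_5\psi\Bigr)d\bx ,
\end{equation}
where $\bp=-i\nabla$ and the matrices $\alpha_j$ anticommute. For $\kappa=0$ this is the pseudoscalar $\mathsf{Yukawa}_4$ model, which is expected to be trivial. We treat all $\kappa>0$ and all $g\ne0$. Two is the lowest order of a local kinetic operator for which the interaction is superrenormalizable. At large momenta the kinematics is that of the Nelson model.

\subsection*{Vacuum polarization in the Hamiltonian approach: earlier results}

Nelson \cite{N64} renormalized the emission and absorption of scalar quanta by Schr\"odinger particles. Eckmann \cite{E} treated relativistic particles in $2+1$ dimensions, with the vacuum polarization terms omitted. For recent work on spin-boson and Lee models see \cite{FH,CMNP}. Alvarez and M\o ller \cite{AM} studied fermion-boson toy models in which the vacuum is polarized, but for which an energy subtraction in Fock space suffices.

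With pair creation included, Glimm and Jaffe \cite{GJ70} proved self-adjointness of the $\mathsf{Yukawa}_2$ Hamiltonian, which still acts in Fock space. Seiler \cite{Se} treated this model by integrating out the fermions. Magnen and S\'en\'eor \cite{MS} constructed the Euclidean pseudoscalar $\mathsf{Yukawa}_3$ model by a phase cell expansion; see also the survey \cite{Su}. The use of higher spatial derivatives to improve power counting is familiar in perturbation theory \cite{AH}.

An infinite wave function renormalization, that is, a change of Hilbert space, was carried out by Glimm \cite{G} for $(\varphi^4)_3$ and by Ginibre and Velo \cite{GV} for quadratic interactions. Falconi, Hinrichs and Valent\'in Mart\'in \cite{FHV} recently turned it into a scheme that yields self-adjoint operators as generalized resolvent limits. They applied it to the van Hove--Miyatake, spin-boson and Nelson models. Their ultraviolet divergent dressings are coherent displacements attached to a fixed source. We take their notion of convergence as our goal, for a model in which the divergence comes from the interacting vacuum itself.

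\subsection*{Results and strategy}

Let $H_\Lambda$ be \eqref{eq:formal} with a cutoff $\Lambda$ and the explicit mass counterterms of Definition~\ref{def:H}, and let $E_\Lambda$ be its ground state energy. Our main result is Theorem~\ref{thm:main}. It provides unitaries $U_\Lambda$ from Fock space onto a renormalized space such that
\[
U_\Lambda e^{-\beta(H_\Lambda-E_\Lambda)}U_\Lambda^*\longrightarrow e^{-\beta H_\ren}\qquad\text{in trace norm, for all }\beta>0,
\]
and such that the Weyl operators and Fermi fields converge strongly. The limiting representation is disjoint from the Fock representation, and no eigenstate of $H_\ren$ is quasi-free. The volume and $\kappa>0$ are fixed throughout. We make no claim about the thermodynamic limit or about the Lorentz invariant case $\kappa=0$.

The proof uses no cluster or phase cell expansion. It is organized as follows.
\begin{itemize}
\item In \S\ref{sec:model} we absorb the static one-loop polarization into the dispersion relation of the bosons. This Bogoliubov transformation ceases to be unitary in the limit, and it plays the part of the singular dressing. We then integrate out the fermions.
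\item In \S\ref{sec:det} we show that the remaining determinant converges in every $L^p$ space of the dressed Gaussian measure. The main point is stability at large fields. We apply Carleman's determinant inequality, whose use in this context goes back to \cite{Se}, around a typical field \emph{plus a large constant}. The constant produces a negative quadratic term that dominates all logarithmic losses. Gaussian isoperimetry turns this into a tail bound, in the spirit of the variational method of \cite{BG}, and Nelson's argument \cite{N66} makes the bound uniform in $\Lambda$.
\item In \S\ref{sec:ren} we recover the Hilbert space, the Hamiltonian and the fields from the limits of thermal traces.
\end{itemize}

\subsection*{Notation}
\begin{itemize}
\item The cutoff $\Lambda$ is always large. Constants $C$ and $\delta>0$ may change from line to line, and do not depend on $\Lambda$.
\item $\|\cdot\|_p$ is the Schatten norm of an operator, $|\cdot|_p$ and $|\cdot|_{H^1}$ are norms of functions on space-time, and $\tr$ is the trace over spinor indices.
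\item For Hilbert--Schmidt operators $A,B$ we use \cite[Ch.~9]{Si}
\begin{equation}\label{eq:carleman}
|\dett(1+A)|\le e^{\|A\|_2^2/2},\qquad \dett\bigl((1+B)(1+A)\bigr)=\dett(1+B)\dett(1+A)e^{-\Tr BA}.
\end{equation}
For a function $f$ and a Fourier multiplier $a$ we use $\|fa\|_p\le C|f|_p\|a\|_{\ell^p}$, $p\ge2$ \cite[Ch.~4]{Si}.
\item A $\Lambda$-dependent random variable is \emph{negligible} if its $L^p$ norm is at most $Cp^C\Lambda^{-\delta}$ for all $p\ge2$. For a Gaussian polynomial of fixed degree, possibly Hilbert space valued, it suffices to check $p=2$, by hypercontractivity \cite{J}.
\end{itemize}

\section{The Yukawa Model and its Gaussian Dressing}\label{sec:model}

\subsection{The model in the Fock representation}

Fix $L,m,\mu,\kappa>0$ and $g\in\mathbb R\setminus\{0\}$. Let $\T^3=\mathbb R^3/L\mathbb Z^3$, and write $\int_\bk=L^{-3}\sum_\bk$ for sums over its dual lattice. Let $\alpha_0,\dots,\alpha_5$ be anticommuting Hermitian involutions on $\mathbb C^d$. We also allow $\alpha_1=\alpha_2=\alpha_3=0$. Put
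\[
h(\bq)=\sum_{j=1}^3\alpha_jq_j+\alpha_4(m+\kappa\bq^2),\qquad \Omega(\bq)=|h(\bq)|,\qquad\omega(\bk)=\sqrt{\bk^2+\mu^2}.
\]
Here $\Omega$ is a scalar, comparable to $\jb\bq^2=1+\bq^2$. Let $\cH_0$ be the Fock space of the free Fermi field $\psi$ with one-particle Hamiltonian $h$ and filled Dirac sea, tensored with that of the free real scalar field $(\phi,\pi)$ with dispersion $\omega$. Let $H_0\ge0$ be the free Hamiltonian. By \emph{field operators} we mean the Weyl operators $e^{i(\phi(f)+\pi(f'))}$ and the operators $\psi(f),\psi(f)^*$, with trigonometric polynomials as test functions.

\begin{defn}[Fock Yukawa Hamiltonian]\label{def:H}
A cutoff function is an even $\chi_1\in C_c^\infty(\mathbb R^3;[0,1])$ that equals $1$ on the unit ball. With $\chi(\bk)=\chi_1(\bk/\Lambda)$, $\phi_\Lambda=\chi\phi$ and $\psi_\Lambda=\chi\psi$, we set
\[
H_\Lambda=H_0+\int_{\T^3}\Bigl(g\,\phi_\Lambda\psi_\Lambda^*\alpha_5\psi_\Lambda-\delta m\;\psi_\Lambda^*\alpha_4\psi_\Lambda+\tfrac12\,\delta\mu^2\,\phi_\Lambda^2\Bigr)d\bx,
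\]
\[
\delta m=\frac{g^2}{2\kappa}\int_\bk\frac{\chi^4}{\omega^3},\qquad\delta\mu^2=\frac{d\,g^2}2\int_\bq\frac{\chi^4}{\Omega}.
\]
\end{defn}

The counterterms grow like $\log\Lambda$ and $\Lambda$. Only finitely many modes interact, and on them $H_\Lambda$ is a harmonic oscillator plus an affine matrix potential. Hence $H_\Lambda$ is self-adjoint and $e^{-\beta H_\Lambda}$ is of trace class. The matrix $\alpha_0$ is used only in the proofs.

\begin{exs}\leavevmode
\begin{itemize}
\item \emph{Nucleons and neutral pions.} Let $d=8$, with Dirac matrices $\gamma^\nu$ and isospin matrices $\tau_a$. Take $\alpha_j=\gamma^0\gamma^j$ for $j=1,2,3$, $\alpha_4=\gamma^0$, $\alpha_5=i\gamma^0\gamma^5\tau_3$ and $\alpha_0=i\gamma^0\gamma^5\tau_1$. The interaction is $g\phi\,\bar\psi i\gamma^5\tau_3\psi$, and $\kappa\bar\psi\bp^2\psi$ is a Wilson term.
\item \emph{Schr\"odinger pairs.} Let $d=2$, $\boldsymbol\alpha=0$ and $(\alpha_5,\alpha_0,\alpha_4)=(\sigma_x,\sigma_y,\sigma_z)$. Writing $\psi=(b_+,b_-^*)$, we obtain two species of fermions with energy $m+\kappa\bp^2$ and the interaction $g\phi\,(b_+^*b_-^*+b_-b_+)$.
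\end{itemize}
\end{exs}

\subsection{The dressed dispersion relation}

Fix $\beta>0$ and let $\T=(\mathbb R/\beta\mathbb Z)\times\T^3$. Momenta $q=(q_0,\bq)$ are dual to functions that are antiperiodic in time, and $k,p$ to periodic ones. We write $\int_q=|\T|^{-1}\sum_q$, and
\[
\jb q=(|q_0|+\jb\bq^2)^{1/2},\qquad\Delta(k)=(k_0^2+\jb\bk^2)^{-1}.
\]
There are $O(\lambda^5)$ momenta with $\jb q\le\lambda$. For $a,a'<5<a+a'$ we have the elementary bounds
\begin{equation}\label{eq:conv}
\int_q\jb q^{-a}\jb{q+p}^{-a'}\le C\jb p^{5-a-a'},\qquad\sum_{k_0}\Delta(k)\le C\jb\bk^{-1},\qquad\Delta(k)\le C\jb k^{-2}.
\end{equation}

A dot denotes either $\Lambda\partial_\Lambda$ or the derivative, at fixed $\Lambda$, along the segment between two cutoff functions. In both cases $\dot\chi$ is supported in $\Lambda\le|\bk|\le C\Lambda$, and $\chi,\dot\chi$ are bounded with gradients $O(\jb\bk^{-1})$. A quantity whose dot is $O(\Lambda^{-\delta})$ converges as $\Lambda\to\infty$, and its limit does not depend on $\chi_1$.

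We write $f\in\cO(\mathsf w)$ if for every $\epsilon>0$ there are $C,\delta>0$ such that
\[
|f(q)|+\Lambda^\delta|\dot f(q)|\le C\,\mathsf w(q)\jb q^\epsilon,
\]
and likewise for functions of several momenta or of none. These classes are multiplicative. All the sums to which we apply this notation converge with a power to spare, so it suffices to estimate them for $\epsilon=0$.

The matrices $\gamma_0=\alpha_0$ and $\gamma_j=-i\alpha_0\alpha_j$, $1\le j\le5$, satisfy the same relations as the $\alpha_j$. On the space $\mathcal K$ of antiperiodic spinors on $\T$ we consider the self-adjoint operator
\[
D=-i\alpha_0(\partial_t+h)=\gamma_0q_0+\sum_{j=1}^3\gamma_jq_j+\gamma_4(m+\kappa\bq^2).
\]
Its modulus $|D|=(q_0^2+\Omega^2)^{1/2}$ is comparable to $\jb q^2$. We set
\[
\Theta=D/|D|,\qquad S=\chi^2D^{-1}\in\cO(\jb q^{-2}),\qquad B(p)=\int_q\tr S(q)S(q+p).
\]
Let $B_\infty$ be defined as $B$, with $\beta^{-1}\sum_{q_0}$ replaced by $\int dq_0/2\pi$. A residue computation gives
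\begin{equation}\label{eq:bubble}
B_\infty(p)=\frac12\int_\bq\chi^2\chi'^2\tr\Bigl(1+\frac{hh'}{\Omega\Omega'}\Bigr)\frac{\Omega+\Omega'}{p_0^2+(\Omega+\Omega')^2},
\end{equation}
where primes denote evaluation at $\bq+\bp$. In particular $\delta\mu^2=g^2B_\infty(0)$.

\begin{defn}[Dressed dispersion]
We set $b(\bp)=g^2B_\infty(0,\bp)\ge0$, $\Pi=\delta\mu^2-b$ and $\varpi^2=\omega^2+\chi^2\Pi$.
\end{defn}

\begin{lem}\label{lem:Pi}
We have $0\le\Pi(\bp)\le C\jb\bp$ and $|\dot\Pi(\bp)|\le C\jb\bp\min(1,\jb\bp/\Lambda)^{1/2}$. For large $\bp$, $\lim_{\Lambda\to\infty}\Pi(\bp)\ge|\bp|/C$.
\end{lem}

\begin{proof}
Expanding the square shows that
\[
\Pi(\bp)=\frac{g^2}2\int_\bq\int\frac{dq_0}{2\pi}\,\tr\bigl(S(q_0,\bq+\bp)-S(q)\bigr)^2\ge0 .
\]
For $|\bq|\ge2|\bp|$ the difference is at most $C|\bp|\jb\bq^{-1}\jb q^{-2}$. Elsewhere we bound its two terms separately. Since $\int\jb q^{-4}dq_0\le C\jb\bq^{-2}$, both regions contribute $O(\jb\bp)$. The same integral with $\dot S$ in place of $S$ is at most $C\min(\Lambda,\bp^2/\Lambda)$, and the Cauchy--Schwarz inequality gives the bound on $\dot\Pi$. For the lower bound, restrict to $\jb q\le|\bp|/C$, where $S(q)$ dominates.
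\end{proof}

Let $\xi$ be real white noise on $\T$, with law $\PP$. We define
\[
\Phi=(k_0^2+\varpi^2)^{-1/2}\xi,\qquad\varphi=\chi\Phi=\sqrt c\,\xi,\qquad c(k)=\frac{\chi^2}{k_0^2+\varpi^2}.
\]
The field $\varphi$ is almost surely continuous. By Lemma~\ref{lem:Pi},
\begin{equation}\label{eq:c}
\sqrt c+|(\sqrt c)^{\displaystyle\cdot}|\le C\Delta^{1/2},\qquad|(\sqrt c)^{\displaystyle\cdot}|\le C\Lambda^{-1/2}\Delta^{1/2}\quad\text{for }|\bk|<\Lambda .
\end{equation}
In particular $\sqrt c\in\cO(\Delta^{1/2})$.

\subsection{Integrating out the fermions}

For a bounded real function $w$ on $\T$, put
\[
V_1=g\gamma_5\,\chi w\chi,\qquad V_2=-\delta m\,\gamma_4\chi^2,\qquad T_j=|D|^{-1/2}V_j|D|^{-1/2},\qquad K_j=\Theta T_j .
\]
The $T_j$ are self-adjoint Hilbert--Schmidt operators. The Matthews--Salam weight is
\[
\rho(w)=\exp\Bigl(-\delta m\sum_q\tr S(q)\gamma_4-\tfrac12\jb{w,bw}\Bigr)\dett(1+K_1+K_2).
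\]

For field operators $A_i$ and $0\le t_1<\dots<t_r<\beta$, consider
\begin{equation}\label{eq:trace}
\Tr\bigl(e^{-(\beta-t_r)H_\Lambda}A_r\,e^{-(t_r-t_{r-1})H_\Lambda}\cdots A_1e^{-t_1H_\Lambda}\bigr),
\end{equation}
extended to other orderings of the times with the usual signs. By H\"older's inequality its modulus is at most $\Tr e^{-\beta H_\Lambda}\prod\|A_i\|$. It vanishes unless $\psi$ and $\psi^*$ occur equally often, say $n$ times. We smear each Fermi field in space and time with a normalized plane wave in $\mathcal K$, of momentum $q^{(i)}$, and call the result a \emph{correlation}.

\begin{prop}\label{prop:FK}
Each correlation equals
\[
\pm e^{-\beta C_\Lambda}Z^0_\Lambda(\beta)\prod_{i=1}^{2n}|D(q^{(i)})|^{-1/2}\;\E\Bigl[e^{\ell}\,\rho(w)\det\bigl(f'^*(\Theta+T_1+T_2)^{-1}f\bigr)\Bigr],\qquad w=\varphi+u,
\]
where the integrand is extended by continuity to the zeros of $\rho$, and:
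\begin{itemize}
\item $C_\Lambda$ does not depend on $\beta$, and $Z^0_\Lambda$ is the free partition function for the dispersions $\Omega$ and $\varpi$;
\item the columns of $f,f':\mathbb C^n\to\mathcal K$ are normalized plane waves with the momenta $q^{(i)}$;
\item $u$ is deterministic and independent of $\Lambda$, has finitely many spatial modes, and has bounded variation in time;
\item $\ell$ is an affine function of finitely many spatial modes of $\Phi$, and $e^\ell$ converges in every $L^p$, $p<\infty$.
\end{itemize}
If the Weyl operators are of the form $e^{i\phi(f_j)}$, then $u=0$ and $\ell=i\sum_j\Phi(t_j,f_j)$.
\end{prop}

\begin{proof}
Adding $\frac12\jb{\phi_\Lambda,\Pi\phi_\Lambda}$ to the free boson Hamiltonian gives, up to a constant, oscillators of frequencies $\varpi$. Their periodic Euclidean process is $\Phi$. We apply the Feynman--Kac formula for matrix potentials.

An operator $e^{i\pi(f')}$ makes the path jump. Write the path as $\Phi+u$, where $u$ is the periodic function of time average zero that has the prescribed jumps and otherwise a constant slope $u'$. This changes the Gaussian weight by the factor $\exp(-\jb{u,\varpi^2\Phi}-\frac12\jb{u,\varpi^2u}-\frac12|u'|_2^2)$. Together with the phases, this factor is $e^\ell$. It converges because each $\varpi(\bk)$ does.

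Given the path, the finitely many interacting Fermi modes evolve with the one-particle Hamiltonian $h+\mathsf v(t)$, where $\mathsf v=i\alpha_0(V_1+V_2)$. Replace $\mathsf v$ by $z\mathsf v$, and let $G_z=(\partial_t+h+z\mathsf v)^{-1}$. The fermionic partition function is entire in $z$, with logarithmic derivative $\int\Tr\mathsf v(t)G_z(t,t+0)\,dt$. The part $\Tr(G_z-G_0)\mathsf v$ is the logarithmic derivative of $\dett(1+zK_1+zK_2)$. The part with $G_0$ equals $-\delta m\sum_q\tr S\gamma_4$: the jump of $G_0$ does not contribute since $\mathsf v$ is traceless, and $\tr S\gamma_5=0$. Insertions of Fermi fields are given by Wick's rule, with propagator $G_1=(D+V_1+V_2)^{-1}(-i\alpha_0)$.
\end{proof}

All estimates below are uniform in the times, in the frequencies $q_0^{(i)}$, and in Weyl test functions from a bounded subset of a finite-dimensional space. Indeed, about $u$ we only use its spatial Fourier support and the bounds $|u|_\infty\le C$ and $|\hat u(p)|\le C(1+|p_0|)^{-1}$.

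\section{Renormalization of the Fermion Determinant}\label{sec:det}

We assign the order $j$ to $K_j$. Conjugation by $\gamma_5$ changes the sign of $K_1$ and fixes $K_2$, so traces of odd order vanish. The terms of $\log\rho$ up to order five therefore add up to
\[
\cP(w)=-\delta m\sum_q\tr S\gamma_4-\tfrac12\jb{w,bw}-\tfrac12\Tr K_1^2-\tfrac12\Tr K_2^2+\Tr K_2K_1^2-\tfrac14\Tr K_1^4 .
\]

\subsection{The terms of order two and four}

These terms involve the self-energies
\begin{gather*}
\Sigma(q)=g^2\int_kc(k)S(q+k)-\delta m\,\gamma_4,\qquad\Pi_1(p)=b(\bp)-g^2B(p),\\
\Pi_\times(p)=g^4\int_k\int_qc(k)\tr S(q)S(q+k)S(q+k+p)S(q+p).
\end{gather*}
To control their dependence on $\beta$ we localize in time. Regard $S$ and $c$ as functions of a real frequency. Multiply their kernels by a smooth even function of $t$ that equals $1$ near $0$ and vanishes for $|t|\ge\beta/10$, and call the results $S^\circ,c^\circ$. The kernels decay like $e^{-|t|\Omega}$ and $e^{-|t|\varpi}$, so
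\begin{equation}\label{eq:loc}
S-S^\circ\in\cO(\jb q^{-n}),\qquad c-c^\circ\in\cO(\jb k^{-n})\qquad\text{for all }n.
\end{equation}
A connected graph with at most four vertices and with propagators $S^\circ,c^\circ$ does not change if its frequency sums are replaced by integrals, because none of its cycles can wind around the time circle.

\begin{lem}\label{lem:self}
We have $\Sigma\in\cO(1)$, $\;\Pi_1\in\cO(p_0^2\jb p^{-3}+\jb p^{-2})$ and $\Pi_\times\in\cO(\jb\bp^{-1})$.
\end{lem}

\begin{proof}
Let $s(\bk)=\chi^2\gamma_4/\kappa\omega^2$. Since
\[
\beta^{-1}\sum_{k_0}c(k)=\chi^2\,\frac{\coth(\beta\varpi/2)}{2\varpi}\in\frac{\chi^2}{2\omega}+\cO(\jb\bk^{-2}),
\]
we have $g^2\int_kc\,s-\delta m\,\gamma_4\in\cO(1)$. Put $y=\jb q\jb\bk^{-1}+|k_0|\jb\bk^{-2}$. For $0<\epsilon<1$, the difference $S(q+k)-s(\bk)$ and its dot are bounded by
\[
C\,y^\epsilon\bigl(\jb{\bq+\bk}^{-2}+\jb\bk^{-2}\bigr).
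\]
This is clear for $y\ge1/4$. For $y<1/4$ it follows from $D(q+k)=\kappa\omega(\bk)^2\gamma_4+O(y\jb\bk^2)$ and the gradient bound on $\chi,\dot\chi$. Now $\sum_{k_0}\Delta(k)y^\epsilon\le C\jb q^\epsilon\jb\bk^{-1-\epsilon}$, so the sum over $k$ is $O(\jb q^\epsilon)$, with a power of $\jb\bk$ to spare. The dot of the difference vanishes unless $|\bq|+|\bk|\ge\Lambda$. Hence $\Sigma\in\cO(1)$.

By \eqref{eq:loc} and the remark after it, $B-B_\infty\in\cO(\jb p^{-2})$. By \eqref{eq:bubble}, the summand of $B_\infty(0,\bp)-B_\infty(p)$ is in $\cO\bigl(p_0^2\jb\bq^{-2}(\jb p+\jb\bq)^{-4}\bigr)$. Summing over $\bq$ gives the claim on $\Pi_1$.

In $\Pi_\times$ we can pair adjacent propagators in two ways. The Cauchy--Schwarz inequality and \eqref{eq:conv} then bound the sum over $q$ by $C\max(\jb\bk,\jb\bp)^{-3}$. Summing against $\Delta(k)$ gives $C\jb\bp^{-1}$.
\end{proof}

\begin{prop}\label{prop:poly}
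Let $\mathsf P=\cP(\varphi+u)-\E\,\cP(\varphi)$. Then:
\begin{itemize}
\item $\mathsf P$ is a polynomial of degree four in $\xi$ with bounded $L^2$ norm, and $\dot{\mathsf P}$ is negligible;
\item the values of $\beta^{-1}\E\,\cP(\varphi)$ at any two inverse temperatures differ by a quantity in $\cO(1)$.
\end{itemize}
\end{prop}

\begin{proof}
We Wick order with respect to $c$ and use $\gamma_5S\gamma_5=-S$. Contractions of adjacent factors $K_1$ combine with $K_2$ to give $\Sigma$. Thus
\begin{gather}
\cP(w)-\E\,\cP(\varphi)=-\tfrac12:\!\jb{w,(\Pi_1+\Pi_2)w}\!:\;-\;\tfrac14:\!\Tr K_1^4\!:\;,\label{eq:wick}\\
|\T|^{-1}\E\,\cP(\varphi)=-\delta m\int_q\tr S\gamma_4-\frac12\int_p\Pi_1c-\frac12\int_q\tr(S\Sigma)^2-\frac14\int_p\Pi_\times c,\label{eq:vac}
\end{gather}
where, by Lemma~\ref{lem:self} and \eqref{eq:conv},
\[
\Pi_2(p)=2g^2\int_q\tr S(q)\Sigma(q)S(q)S(q+p)+\Pi_\times(p)\in\cO(\jb\bp^{-1}).
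\]

For the first claim we insert $w=\sqrt c\,\xi+u$ in \eqref{eq:wick} and bound the $\ell^2$ norms of the Wiener chaos kernels. The kernel $(\Pi_1+\Pi_2)c$ is in $\cO(\jb p^{-3}+\jb\bp^{-1}\Delta)$, which is square summable. The quadratic terms containing $u$ are controlled by $|\hat u|^2\le C\Delta$ and by $\sum_p|\hat u(p)|^2\jb p^{3/2}<\infty$.

The kernel of $\Tr K_1^4$, with momenta $p_1+\dots+p_4=0$, is a sum over $q$ of four propagators $S_1,\dots,S_4$. Write $\prod|S_i|=\prod(|S_i||S_{i+1}|)^{1/2}$. By H\"older's inequality and \eqref{eq:conv}, the kernel is in $\cO(\prod\jb{p_i}^{-3/4})$. Legs carrying $u$ are then absolutely summable. The $n\le4$ Gaussian legs have variance at most $C\|\mathsf f^{*n}\|_{\ell^\infty}$, where $\mathsf f=\jb p^{-3/2}\Delta$. This is finite by Young's inequality, because $\sum_p\mathsf f^{4/3}\le C\sum_\bp\jb\bp^{-11/3}$. All these sums have a power to spare, so the dotted kernels have norm $O(\Lambda^{-\delta})$.

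For the second claim, localize in time at the smaller of the two values of $\beta$. Regard \eqref{eq:vac} as a functional of $(S,c)$, with $\delta m$ and $b$ frozen. At $(S^\circ,c^\circ)$ it takes the same value for both temperatures. It remains to check that replacing first $c$ by $c^\circ$, and then $S$ by $S^\circ$, changes it by $\cO(1)$.

By \eqref{eq:loc}, each replacement changes $\Sigma$ by $\cO(\jb q^{-2})$. So the summand of the third term changes by $\cO(\jb q^{-6})$, which is summable. The first two terms together change by $\frac12\int\Pi_1(c-c^\circ)$ in the first step. In the second step they change by $-\frac12\int\tr(S-S^\circ)(\Sigma'+\Sigma'')$, where $\Sigma',\Sigma''\in\cO(1)$ are the values of $\Sigma$ before and after that step. Both changes are in $\cO(1)$.

The change in the last term is a sum of graphs with one rapidly decaying line. If this is a boson line, we use the bound on $\Pi_\times$. If it is a fermion line, we may call its momentum $q$. With $\mathsf f_q(\bk)=\jb\bk^{-1}\jb{\bq+\bk}^{-2}$, the remaining sums are bounded by
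\[
C\sum_{\bk,\bp}\mathsf f_q(\bk)\,\mathsf f_q(\bp)\jb{\bq+\bk+\bp}^{-2}\le C\|\mathsf f_q\|_{\ell^{4/3}}^2\bigl\|\jb\cdot^{-2}\bigr\|_{\ell^2}\le C.\qedhere
\]
\end{proof}

\subsection{The remainder}

The weight $\rho$ may vanish or change sign. We separate its zeros by means of the trace class operator $N=|D|^{-3}$. For $z\in[0,1]$, let
\[
K_6=i\Theta N,\qquad K(z)=zK_1+z^2K_2+z^6K_6,\qquad R(z)=(1+K(z))^{-1},
\]
and write $K=K(1)$, $R=R(1)$. Let $P_\lambda$ be the projection onto $\jb q<\lambda$. For a dyadic decomposition $w=\sum_{j\ge0}w_j$ in the spatial momentum, put $|w|_*=\sum_j2^{-j}|w_j|_\infty$.

\begin{lem}\label{lem:det}
Let $X\ge\log\Lambda+|w|_*$ and $\lambda\ge1$. Then, for $j=1,2$,
\begin{gather}
\bigl\|(\jb q+\lambda)^{-1}V_j(\jb q+\lambda)^{-1}\bigr\|+\|P_\lambda^\perp K_jP_\lambda^\perp\|\le CX/\lambda,\label{eq:high}\\
\|K_j\|_{5/j}\le CX^2,\qquad\|K_1\|_{5/2}\le C\log\Lambda\;|w|_{5/2},\label{eq:schatten}\\
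\|R(z)\|\le CX^{14}.\label{eq:res}
\end{gather}
\end{lem}

\begin{proof}
The claims for $V_2$ and $K_2$ follow from $\delta m\le C\log\Lambda$. For $i\ge1$, multiplication by $w_i$ only connects two momenta of which at least one has $|\bq|\ge2^i/C$. So $w_i$ contributes at most $C2^{-i}|w_i|_\infty/\lambda$ to \eqref{eq:high}, and the same is trivially true for $i=0$.

The rank of $K_1-P_\lambda^\perp K_1P_\lambda^\perp$ is at most $C\lambda^2\min(\lambda,\Lambda)^3$. By \eqref{eq:high} this bounds the number of singular values of $K_1$ above $CX/\lambda$. Summing over dyadic $\lambda$ gives $\|K_1\|_5^5\le CX^5\log\Lambda$. The last bound in \eqref{eq:schatten} follows from $\||w|^{1/2}\chi|D|^{-1/2}\|_5\le C|w|_{5/2}^{1/2}(\log\Lambda)^{1/5}$.

For $z\le1/(CX)$, \eqref{eq:res} follows from the Neumann series. For larger $z$, write $\Theta(1+K(z))=\Theta+T+iz^6N$, where $T$ is self-adjoint and $\|T\|\le CX$. Choose $\lambda=CX$ such that $\|P_\lambda^\perp(T+iz^6N)P_\lambda^\perp\|\le\frac12$. Let $f$ be a unit vector and $\epsilon=\|(1+K(z))f\|$. Taking an imaginary part gives $z^6\jb{f,Nf}\le\epsilon$, whence $\|P_\lambda f\|^2\le CX^{12}\epsilon$. Projecting with $P_\lambda^\perp$ gives $\frac12\|P_\lambda^\perp f\|\le\epsilon+CX\|P_\lambda f\|$. Hence $\epsilon\ge X^{-14}/C$. Since $K(z)$ is compact, \eqref{eq:res} follows.
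\end{proof}

Thus $\mathcal L(z)=\log\dett(1+K(z))$ has a continuous branch with $\mathcal L(0)=0$. Let $\cR(w)$ be its Taylor remainder of order six,
\[
\cR(w)=\frac1{5!}\int_0^1(1-z)^5\mathcal L^{(6)}(z)\,dz .
\]
Since $\Tr K_6=0$, we have
\begin{equation}\label{eq:factor}
\rho(w)=e^{\cP(w)+\cR(w)}\,\tau,\qquad\tau=\det(1-RK_6).
\end{equation}
The derivative $\mathcal L^{(6)}$ is a sum of traces of products of $R(z)$ and of factors $K_j$ whose total order is at least six. By \eqref{eq:schatten}, total order five already suffices for a bound in trace norm. So we may also differentiate once in $w$, along any bounded direction $v$, and obtain
\begin{equation}\label{eq:Rbound}
|\cR(w)|\le CX^C,\qquad|\cR'(w)v|\le CX^C|v|_{5/2}.
\end{equation}

For the rest of this subsection, $w=\varphi+u$ and
\[
X=\log\Lambda+|w|_*+|\dot\varphi|_*+\Lambda^{1/2}|\mathbf 1_{|\bk|<\Lambda}\dot\varphi|_* .
\]
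By \eqref{eq:c}, the three stationary Gaussian fields that occur here have spectral densities at most $C\Delta$, supported in $|\bk|\le C\Lambda$. Their $j$-th dyadic blocks have variance at most $C2^{2j}$, and their increments over a distance $r$ have variance at most $C2^{3j}r$. Dudley's entropy bound and Gaussian concentration give
\begin{equation}\label{eq:X}
\|X\|_{L^p}\le C\sqrt p\,(\log\Lambda)^{3/2}.
\end{equation}
Positive powers of negligible variables, and their products with $X^C$, are therefore negligible. The operators $\dot K_j$ satisfy \eqref{eq:high} and the first bound in \eqref{eq:schatten}, by the same proof.

The operator $\dot K_1$ is not small, since it connects low momenta to momenta of size $\Lambda$. As for the Anderson Hamiltonian \cite{AC}, one step of the resolvent expansion exhibits its cancellation against $\dot K_2$. Let $Q$ be the projection onto $|\bq|\ge\Lambda/2$.

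\begin{prop}\label{prop:rem}
The random variables $\dot\cR$ and $\|Q^\perp\dot RQ^\perp\|$ are negligible.
\end{prop}

\begin{proof}
Split $\dot K_1=Q^\perp\dot K_1Q^\perp+Q\dot K_1+Q^\perp\dot K_1Q$, and define
\[
Y(z)=zQ^\perp\dot K_1Q^\perp+z^2\dot K_2-zK(z)Q\dot K_1-zQ^\perp\dot K_1QK(z)=zY_1+z^2Y_2+z^3Y_3+z^7Y_7 .
\]
From $\dot R=-R\dot KR$ and $R=1-RK=1-KR$ we obtain
\[
Q^\perp\dot RQ^\perp=-Q^\perp R\,Y(1)\,RQ^\perp .
\]
We use the same identities in $\dot{\mathcal L}(z)=\Tr(R(z)-1)\dot K(z)$ and remove the Taylor polynomial of degree five. This gives
\[
\dot\cR=\sum_{n=1}^3\Tr R^{[6-n]}Y_n+\Tr RY_7,
\]
where $R^{[k]}$ is $R$ minus the Taylor coefficients of $R(z)$ of order less than $k$. The operator $(1+K)R^{[k]}$ is a finite sum of words in the $K_j$ of order at least $k$. Hence $\|R^{[k]}\|_{5/k}\le CX^C$ for $k\le5$. Likewise $\|Y_n\|_{5/n}\le CX^C$ for $n\le3$. By H\"older's inequality and interpolation,
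\[
|\Tr R^{[6-n]}Y_n|\le CX^C\|Y_n\|_{5/(n-1)}\le CX^C\|Y_n\|^{1/n}.
\]
Moreover $\|Y_7\|_1\le CX\|NQ\|_1\le CX/\Lambda$. It remains to show that $\|Y_n\|$ is negligible for $n\le3$.

Only the modes $|\bk|<\Lambda$ of $\dot\varphi$ enter $Y_1$, so $\|Y_1\|\le CX\Lambda^{-1/2}$. Also $\|Y_3\|\le CX\|K_2Q\|\le CX^2\Lambda^{-2}$. For
\[
Y_2=\dot K_2-K_1Q\dot K_1-Q^\perp\dot K_1QK_1
\]
take $\lambda=\Lambda^{1/4}$, so that $Q\le P_\lambda^\perp$. By \eqref{eq:high}, both $\|P_\lambda^\perp Y_2\|$ and $\|Y_2P_\lambda^\perp\|$ are at most $CX^2/\lambda$. The remaining block $P_\lambda Y_2P_\lambda$ does not involve $u$. Its expectation is the multiplier
\[
P_\lambda D^{-1}\Bigl(\dot\Sigma(q)-g^2\int_k\mathbf 1_{|\bq+\bk|<\Lambda/2}\;\dot c(k)S(q+k)\Bigr),
\]
which is $O(\Lambda^{-\delta})$ by Lemma~\ref{lem:self} and \eqref{eq:c}. The block has $O(\lambda^{10})$ matrix entries. Each is a quadratic polynomial in $\xi$, with variance at most
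\[
C\Lambda^{-4}\sum_{k:\,\Lambda/4\le|\bk|\le C\Lambda}\Delta(k)^2\le C\Lambda^{-4}.
\]
So the Hilbert--Schmidt norm of the centered block is negligible.
\end{proof}

\begin{lem}\label{lem:tau}
For $f,f'$ as in Proposition~\ref{prop:FK}, the random variables
\[
\tau_{f,f'}=\tau\det\bigl(f'^*(\Theta+T_1+T_2)^{-1}f\bigr)
\]
converge in every $L^p$, $p<\infty$. As $n\ge0$ and $f,f'$ vary, their limits do not all vanish.
\end{lem}

\begin{proof}
Let $G=R\Theta=(\Theta+T_1+T_2+iN)^{-1}$ and $\Xi=N^{1/2}GN^{1/2}$. Then $\tau=\det(1-i\Xi)$, and
\[
(\Theta+T_1+T_2)^{-1}=G+iGN^{1/2}(1-i\Xi)^{-1}N^{1/2}G
\]
if $\tau\ne0$. By the Schur complement formula,
\[
\tau_{f,f'}=\det\mathcal B,\qquad\mathcal B=\begin{pmatrix}1-i\Xi&N^{1/2}Gf\\-if'^*GN^{1/2}&f'^*Gf\end{pmatrix}.
\]
This formula also provides the continuous extension to $\tau=0$.

Since $\Xi^*-\Xi=2i\,\Xi^*\Xi$, we have $(1-i\Xi)^*(1-i\Xi)=1-\Xi^*\Xi\le1$. Thus $\mathcal B$ has at most $2n$ singular values above $1$, and they are at most $CX^C$. Consequently $|\det\mathcal B|$ and the norm of the adjugate of $\mathcal B$ are at most $CX^C$. It follows that
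\[
|\dot\tau_{f,f'}|\le CX^C\|\dot{\mathcal B}\|_1,\qquad\|\dot{\mathcal B}\|_1\le C\|Q^\perp\dot RQ^\perp\|+C\|\dot R\|\,\|QN^{1/2}\|_2 .
\]
Both are negligible, by Proposition~\ref{prop:rem} and $\|QN^{1/2}\|_2\le C\Lambda^{-1/2}$. This proves convergence, and it shows that $\Xi$ converges in trace norm to a random operator $\Xi_\infty$.

Expanding in principal minors shows that
\[
\det(1-i\Xi P_\lambda^\perp)=\tau\det\bigl(1+i(\Theta+T_1+T_2)^{-1}NP_\lambda\bigr)
\]
is a finite linear combination of the $\tau_{f,f'}$, with coefficients independent of $\Lambda$. Its limit $\det(1-i\Xi_\infty P_\lambda^\perp)$ tends to $1$ as $\lambda\to\infty$.
\end{proof}

\subsection{Stability}

Let $\mathcal F=\operatorname{Re}(\cP+\cR)$. Up to a constant,
\[
\mathcal F(w)=\log|\dett(1+K)|-\tfrac12\jb{w,bw}.
\]
The following bound holds for increments $v$ of arbitrary size.

\begin{lem}\label{lem:concave}
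There is $C$ such that the following holds. Let $X\ge\log\Lambda+|w|_*$, $\;CX^2\le M\le\Lambda$ and $w_M=w+M/g$. Then, for every bounded real $v\in H^1(\T)$,
\[
\mathcal F(w_M+v)-\mathcal F(w_M)-\mathcal F'(w_M)v\le CX^4|v|_2|v|_{H^1}-C^{-1}M^{1/2}|v|_2^2 .
\]
\end{lem}

\begin{proof}
We put the constant into the free operator $D_M=D+M\gamma_5\chi^2$. Its modulus $|D_M|=(|D|^2+M^2\chi^4)^{1/2}$ is comparable to $\jb q^2+M$. With $V_1$ evaluated at $w$, define
\begin{gather*}
T=|D_M|^{-1/2}\bigl(V_1+V_2+i|D|N\bigr)|D_M|^{-1/2},\qquad T_v=g\gamma_5|D_M|^{-1/2}\chi v\chi|D_M|^{-1/2},\\
G_M=\bigl(D_M/|D_M|+T\bigr)^{-1}.
\end{gather*}
By \eqref{eq:high}, $\|T\|\le CXM^{-1/2}\le\frac12$. By \eqref{eq:schatten}, $\|T\|_5\le CX^2$ and $\|T_v\|_{5/2}\le CX|v|_{5/2}$. Since $D_M/|D_M|$ is unitary, it follows that $\|G_M^*G_M-1\|_5\le CX^2$.

Passing from $w_M$ to $w_M+v$ multiplies $1+K$ on the right by an operator similar to $1+G_MT_v$. In the product formula \eqref{eq:carleman}, the trace term is linear in $v$ and is exactly the derivative of $\log\dett(1+K)$. So, by the inequality in \eqref{eq:carleman}, the quantity to be estimated is at most
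\[
\tfrac12\|G_MT_v\|_2^2-\tfrac12\jb{v,bv}\le\tfrac12\|T_v\|_2^2+\tfrac12\|G_M^*G_M-1\|_5\|T_v\|_{5/2}^2-\tfrac12\,\delta\mu^2|v|_2^2+\tfrac12\jb{v,\Pi v}.
\]
The Sobolev embedding $H^1(\T)\subset L^4(\T)$ gives $|v|_{5/2}^2\le|v|_2^{6/5}|v|_4^{4/5}\le C|v|_2|v|_{H^1}$. Lemma~\ref{lem:Pi} gives $\jb{v,\Pi v}\le C|v|_2|v|_{H^1}$. This bounds the second and fourth terms.

For the first term, the Cauchy--Schwarz inequality in momentum space gives
\[
\|T_v\|_2^2\le g^2d\,|v|_2^2\int_q\frac{\chi^4}{|D_M|^2}\le\bigl(g^2B(0)-C^{-1}M^{1/2}\bigr)|v|_2^2 .
\]
Here we used that $B(0)=d\int_q\chi^4|D|^{-2}$, and that $|D|^{-2}-|D_M|^{-2}\ge(2M^2)^{-1}$ on the at least $M^{5/2}/C$ momenta with $|D|\le M$. Finally, $g^2B(0)-\delta\mu^2=-\Pi_1(0)$ is bounded. The linear divergence of the first term thus cancels against the third.
\end{proof}

Let $F_\Lambda=\mathsf P+\cR(\varphi+u)$. The variable $\zeta=\int_{\T^3}\varphi(0,\bx)\,d\bx$ does not depend on $\Lambda$, since $\Pi(0)=0$. For $a\ge0$ we put $F^a_\Lambda=\operatorname{Re}F_\Lambda+a\zeta^2$.

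\begin{lem}\label{lem:tail}
Let $a\ge0$ and $\epsilon,\theta>0$. For all sufficiently large $\Lambda$ and all $r\ge0$,
\[
\PP\bigl(F^a_\Lambda>\Lambda^\theta+\epsilon r^2\bigr)\le e^{-r^2/2}.
\]
\end{lem}

\begin{proof}
Let $M=\Lambda^{\theta'}$, with a small $\theta'>0$. Shifting $\xi$ by $\eta\in L^2(\T)$ shifts $\varphi$ by the bounded function $\sqrt c\,\eta$, and $|\sqrt c\,\eta|_{H^1}\le C|\eta|_2$. Let $\eta_0$ be the constant function with $\sqrt c\,\eta_0=M/g$, so that $|\eta_0|_2\le CM$. Let $\nabla$ be the gradient along $L^2(\T)$.

We claim that, for some $C_1\ge1$ independent of $\theta'$, the event
\[
\mathcal G=\Bigl\{\log\Lambda+|\varphi+u|_*\le(\log\Lambda)^2,\quad|F^a_\Lambda(\xi+\eta_0)|+|\nabla F^a_\Lambda(\xi+\eta_0)|_2\le M^{C_1}\Bigr\}
\]
has probability at least $\frac12$. For the first condition use \eqref{eq:X}. The contribution of $\cR$ to the second is then controlled by \eqref{eq:Rbound} with $X=CM$. For the polynomial $\mathsf P+a\zeta^2$, recall that $\E|\nabla\mathsf Q|_2^2\le4\,\E|\mathsf Q|^2$ whenever $\mathsf Q$ has degree at most four. By Taylor's formula and Proposition~\ref{prop:poly}, the shifted polynomial and its gradient have $L^2$ norms at most $CM^4$. Markov's inequality proves the claim.

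Let $\xi\in\mathcal G$ and $\eta\in L^2(\T)$. We apply Lemma~\ref{lem:concave} with $X=(\log\Lambda)^2$ and $v=\sqrt c\,(\eta-\eta_0)$. The term $a\zeta^2$ adds $a(\int v(0,\bx)\,d\bx)^2\le Ca|v|_2|v|_{H^1}$ to its right-hand side. After optimizing over $|v|_2$, the total is at most
\[
C(X^4+a)^2M^{-1/2}|v|_{H^1}^2\le\tfrac\epsilon4|\eta-\eta_0|_2^2
\]
for large $\Lambda$. If $\theta'<\theta/(2C_1)$, we conclude that
\[
F^a_\Lambda(\xi+\eta)\le M^{C_1}\bigl(1+|\eta-\eta_0|_2\bigr)+\tfrac\epsilon4|\eta-\eta_0|_2^2\le\Lambda^\theta+\epsilon|\eta|_2^2 .
\]
Borell's inequality \cite{Bo} states that, if $\PP(\mathcal G)\ge\frac12$, then $\mathcal G+\{|\eta|_2\le r\}$ has inner probability at least $1-e^{-r^2/2}$. This proves the lemma.
\end{proof}

\begin{prop}\label{prop:Lp}
For every $p<\infty$, $e^{F_\Lambda}$ converges in $L^p$ to a random variable $e^{F}$ that is almost surely nonzero. Moreover $e^{F+a\zeta^2}\in L^p$ for every $a\ge0$.
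\end{prop}

\begin{proof}
By Propositions~\ref{prop:poly} and~\ref{prop:rem}, $\|F_\Lambda-F_{\Lambda'}\|_{L^p}\le Cp^C\Lambda'^{-\delta}$ for $\Lambda\ge\Lambda'$. So $F_\Lambda$ has a finite limit $F$. Markov's inequality, with $p$ a small power of $\Lambda'$, gives a $\theta>0$ such that
\[
\PP\bigl(|F_\Lambda-F_{\Lambda'}|>1\bigr)\le\exp(-\Lambda'^{\,4\theta}).
\]
Fix $\epsilon>0$. For large $t$ and $\Lambda$, apply Lemma~\ref{lem:tail} at $\Lambda'=\min(\Lambda,t^{1/(2\theta)})$. We obtain
\[
\PP(F^a_\Lambda>t)\le e^{-t^2}+\exp\Bigl(-\frac{t-1-\sqrt t}{2\epsilon}\Bigr).
\]
Since $\epsilon$ is arbitrary, $\limsup_\Lambda\|e^{F^a_\Lambda}\|_{L^p}<\infty$ for all $p$. The claims follow from $|e^x-e^y|\le|x-y|(|e^x|+|e^y|)$ and Fatou's lemma.
\end{proof}

\section{Wave Function Renormalization of the Yukawa Model}\label{sec:ren}

\subsection{Wave function renormalization I: renormalized Hilbert space}

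Let $e_\Lambda=C_\Lambda-\E\,\cP(\varphi)|_{\beta=1}$.

\begin{prop}\label{prop:corr}
For every $\beta>0$, each correlation multiplied by $e^{\beta e_\Lambda}\prod_i|D(q^{(i)})|^{1/2}$ converges as $\Lambda\to\infty$. The convergence is uniform in the sense specified after Proposition~\ref{prop:FK}, and the limit does not depend on $\chi_1$. Moreover,
\[
Z(\beta)=\lim_{\Lambda\to\infty}\Tr e^{-\beta(H_\Lambda-e_\Lambda)}>0 .
\]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:FK} and \eqref{eq:factor}, the quantity in question is
\begin{equation}\label{eq:limit}
\pm Z^0_\Lambda(\beta)\,\exp\bigl(\E\,\cP(\varphi)-\beta\,\E\,\cP(\varphi)|_{\beta=1}\bigr)\;\E\bigl[e^\ell e^{F_\Lambda}\tau_{f,f'}\bigr].
\end{equation}
The first factor has a positive limit by dominated convergence, since $\varpi\ge\omega$. So does the second, by Proposition~\ref{prop:poly}. The third converges by Lemma~\ref{lem:tau} and Proposition~\ref{prop:Lp}. The limits do not depend on $\chi_1$ because all our estimates hold for both meanings of the dot.

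Suppose that $Z(\beta)=0$. By the H\"older bound on \eqref{eq:trace}, all the limits then vanish. So, with $u=0$, each $e^F\tau_{f,f'}$ is orthogonal to all the exponentials $\exp(i\sum_j\Phi(t_j,f_j))$ of the limiting field. These are total in $L^2(\PP)$. Hence all the limits $\tau_{f,f'}$ vanish, which contradicts Lemma~\ref{lem:tau}.
\end{proof}

Let $\lambda_{1,\Lambda}\le\lambda_{2,\Lambda}\le\cdots$ be the eigenvalues of $H_\Lambda-e_\Lambda$. Proposition~\ref{prop:corr} at $\beta/2$ gives $e^{-\beta\lambda_{n,\Lambda}}\le C_\beta n^{-2}$. Therefore any subsequential limits $\lambda_n\in\mathbb R\cup\{+\infty\}$ satisfy $\sum_ne^{-\beta\lambda_n}=Z(\beta)$ for all $\beta$. This determines the $\lambda_n$, so each eigenvalue converges. The limit $\lambda_1$ is finite because $Z>0$.

\begin{defn}[Renormalized space and Hamiltonian]
The space $\cH_\ren\subset\ell^2(\mathbb N)$ is the closed span of the basis vectors with $\lambda_n<\infty$. The operator $H_\ren$ acts on it as multiplication by $\lambda_n-\lambda_1$.
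\end{defn}

Let $U_\Lambda:\cH_0\to\ell^2(\mathbb N)$ map an ordered orthonormal eigenbasis of $H_\Lambda$ to the standard basis. Since $E_\Lambda=e_\Lambda+\lambda_{1,\Lambda}$, dominated convergence gives
\begin{equation}\label{eq:semigroup}
U_\Lambda e^{-\beta(H_\Lambda-E_\Lambda)}U_\Lambda^*\longrightarrow e^{-\beta H_\ren}\oplus0\qquad\text{in trace norm.}
\end{equation}

\begin{prop}\label{prop:fields}
We have $\cH_\ren=\ell^2(\mathbb N)$. After multiplying the $U_\Lambda$ by suitable unitaries that commute with $H_\ren$, the operators $U_\Lambda AU_\Lambda^*$ converge strongly for every field operator $A$. The limiting Weyl operators are strongly continuous on every finite-dimensional space of test functions.
\end{prop}

\begin{proof}
We first consider a countable $*$-closed family of field operators: the Weyl operators with rational coefficients in a real Fourier basis, and the Fermi fields of an orthonormal basis of plane waves. Every sequence $\Lambda\to\infty$ has a subsequence along which all the operators $U_\Lambda AU_\Lambda^*$, compressed to $\cH_\ren$, have weak limits $A_\ren$. By \eqref{eq:semigroup}, the normalized traces \eqref{eq:trace} converge along it to those of $H_\ren$ and the $A_\ren$. Let $\jb\cdot_\beta$ be the Gibbs state of $H_\ren$, which is faithful.

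\emph{The fields lose no norm.} Let $A$ be a Weyl operator. The functions
\[
t\longmapsto\Tr\bigl(e^{-(\beta-t)H_\Lambda}A^*e^{-tH_\Lambda}A\bigr)\big/\Tr e^{-\beta H_\Lambda}
\]
converge uniformly on $(0,\beta)$, and each tends to $1$ as $t\downarrow0$. Hence $\jb{A_\ren^*A_\ren}_\beta=1$, and the contraction $A_\ren$ is an isometry.

Now let $A$ be one of the Fermi fields. In an eigenbasis, $iq_0$ times the Fourier coefficient of its normalized two-point function is
\[
\Bigl(\sum_je^{-\beta\lambda_{j,\Lambda}}\Bigr)^{-1}\sum_{j,k}\frac{iq_0}{iq_0+\lambda_{k,\Lambda}-\lambda_{j,\Lambda}}\bigl(e^{-\beta\lambda_{j,\Lambda}}+e^{-\beta\lambda_{k,\Lambda}}\bigr)|A_{jk}|^2 .
\]
As $q_0\to\infty$ this tends to $1$, because $\{A,A^*\}=1$. The corresponding expression for $A_\ren$ tends to $\jb{\{A_\ren,A_\ren^*\}}_\beta$. Since $|q_0|\le|D(q)|$, Proposition~\ref{prop:corr} shows that the convergence in $\Lambda$ is uniform in $q_0$. So the last expectation equals $1$. Weak lower semicontinuity gives $\{A_\ren,A_\ren^*\}\le1$, and by faithfulness equality holds.

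In both cases the norms of $U_\Lambda AU_\Lambda^*\Psi$ and $U_\Lambda A^*U_\Lambda^*\Psi$ converge to those of $A_\ren\Psi$ and $A_\ren^*\Psi$, for all $\Psi\in\cH_\ren$. The convergence is therefore strong on $\cH_\ren$, and the limits satisfy the canonical relations. The anticommutation relations force $\dim\cH_\ren=\infty$, so all the $\lambda_n$ are finite.

\emph{Any two limit points are equivalent.} The traces \eqref{eq:trace} of a limit point are continuous at distinct times, and Proposition~\ref{prop:corr} determines their Fourier coefficients. So any two limit points have the same traces, for all $\beta$. By uniqueness of Dirichlet series, they assign the same trace to every word in the spectral projections $\mathsf E$ of $H_\ren$ and the blocks $\mathsf EA_\ren\mathsf E'$.

Finite-dimensional $*$-representations with the same traces are unitarily equivalent. Hence the compressions of the two limit points to $\{H_\ren\le n\}$ are conjugate under the compact group $\mathcal U$ of unitaries commuting with $H_\ren$. The sets of conjugating elements are closed and decrease with $n$, so they have a common element. All limit points thus lie in one orbit of $\mathcal U$.

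Fix one limit point, and a metric for weak convergence of the countable family. Multiply each $U_\Lambda$ by an element of $\mathcal U$ that minimizes the distance to this point. By compactness the distance tends to zero. As above, the convergence is then strong.

\emph{Regularity.} By Proposition~\ref{prop:corr}, the Gibbs expectation of a Weyl operator $A$ tends to $1$, uniformly in large $\Lambda$, as its test functions tend to zero in a finite-dimensional space. Thus $\|(A-1)U_\Lambda^*\Psi\|\to0$ uniformly in large $\Lambda$, for each eigenvector $\Psi$ of $H_\ren$. This extends the strong convergence to real coefficients and proves continuity.
\end{proof}

\subsection{Wave function renormalization II: renormalized Hamiltonian}

\begin{thm}[Renormalization of the Yukawa model]\label{thm:main}
Let $L,m,\mu,\kappa>0$ and $g\in\mathbb R\setminus\{0\}$. Let $H_\Lambda$ be as in Definition~\ref{def:H}, with ground state energy $E_\Lambda$. There are a Hilbert space $\cH_\ren$, a self-adjoint operator $H_\ren\ge0$ on it, and unitaries $U_\Lambda:\cH_0\to\cH_\ren$ with the following properties as $\Lambda\to\infty$.
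\begin{itemize}
\item[(i)] $U_\Lambda e^{-\beta(H_\Lambda-E_\Lambda)}U_\Lambda^*\to e^{-\beta H_\ren}$ in trace norm, for every $\beta>0$. In particular, $H_\Lambda-E_\Lambda\to H_\ren$ in generalized norm resolvent sense, and $H_\ren$ has compact resolvent and a ground state.
\item[(ii)] For every field operator $A$ and every $t\in\mathbb R$,
\[
U_\Lambda e^{itH_\Lambda}Ae^{-itH_\Lambda}U_\Lambda^*\longrightarrow e^{itH_\ren}A_\ren e^{-itH_\ren}\qquad\text{strongly},
\]
where $A\mapsto A_\ren$ is a regular representation of the canonical commutation and anticommutation relations.
\item[(iii)] The wave function renormalization is infinite. The representation in (ii) is disjoint from the Fock representation, $U_\Lambda\to0$ weakly, and $(H_\Lambda-E_\Lambda+1)^{-1}\to0$ strongly on $\cH_0$.
\item[(iv)] The limit is not Gaussian. In every eigenstate of $H_\ren$, the law of $\phi_\ren(1)$ is absolutely continuous, and $\exp(a\,\phi_\ren(1)^2)$ has finite expectation for all $a>0$. Thus no eigenstate is quasi-free.
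\item[(v)] Up to unitary equivalence, $H_\ren$ and the $A_\ren$ do not depend on the cutoff function.
\end{itemize}
\end{thm}

\begin{proof}
Statements (i) and (ii) follow from \eqref{eq:semigroup} and Proposition~\ref{prop:fields}. Note that \eqref{eq:semigroup} is not affected by unitaries commuting with $H_\ren$, and that it implies strong convergence of the unitary groups. The proof of Proposition~\ref{prop:fields} shows that the limiting correlations determine the theory up to unitary equivalence. So (v) follows from Proposition~\ref{prop:corr}.

Let $\nu$ be the joint law of the Fourier modes of $\phi_\ren$ in the state $\jb\cdot_\beta$. Let $\Phi$, $\tau$ and $\varpi$ now denote the limiting objects, with $u=0$. By \eqref{eq:limit}, $\nu$ is the image under $\xi\mapsto\Phi(0,\cdot)$ of the finite, possibly signed, measure
\begin{equation}\label{eq:nu}
\frac{e^F\tau}{\E[e^F\tau]}\;d\PP .
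\end{equation}
So $\nu$ is absolutely continuous with respect to the Gaussian product measure with variances $\coth(\beta\varpi/2)/2\varpi$. The Fock vacuum gives the Gaussian product measure $\nu_0$ with variances $1/2\omega$. By Lemma~\ref{lem:Pi}, the ratio of these variances differs from $1$ by at least $1/(C|\bk|)$ for large $\bk$. Since $\sum_{\bk\ne0}|\bk|^{-2}=\infty$, Kakutani's theorem gives $\nu\perp\nu_0$.

The spectral measure of the field in any vector of $\cH_\ren$ is absolutely continuous with respect to $\nu$, because the Gibbs state is faithful. In any vector of $\cH_0$ it is absolutely continuous with respect to $\nu_0$. Hence the two representations have no nonzero intertwiner. By (ii), every weak limit point of $U_\Lambda$ is an intertwiner, so $U_\Lambda\to0$ weakly. By (i),
\[
(H_\Lambda-E_\Lambda+1)^{-1}-U_\Lambda^*(H_\ren+1)^{-1}U_\Lambda\longrightarrow0\qquad\text{in norm.}
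\]
As $(H_\ren+1)^{-1}$ is compact, the second operator tends to zero strongly. This proves (iii).

By \eqref{eq:nu}, the Gibbs law of $\phi_\ren(1)$ is absolutely continuous with respect to that of the non-degenerate Gaussian variable $\zeta$. It integrates $e^{ax^2}$ for every $a$, by Lemma~\ref{lem:tau} and Proposition~\ref{prop:Lp}. Every eigenstate is dominated by a multiple of the Gibbs state, and so inherits both properties. No Gaussian law has both, which proves (iv).
\end{proof}

\end{document}
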